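# On non-local uniform algebras in dimension two

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

*We show that every compact surface is the maximal ideal space of a uniform algebra which is not local. Examples were previously known on manifolds of dimension at least three. We also construct a non-local uniform algebra with two generators and, for each $k$, a uniform algebra which is $k$-local but not $(k+1)$-local.* [MSC: 46J10, 46J15, 32E20]

## Introduction

A uniform algebra $A$ is called *local* if it contains every function on its maximal ideal space which agrees, near each point, with some element of $A$. This paper is concerned with how simple the maximal ideal space of a non-local algebra can be.

It was conjectured for some time that all uniform algebras are local. Kallin [**7**] disproved this in 1963 with an algebra $P(X)$, where $X\subseteq\mathbb C^4$. Sidney ([**8**], [**9**], [**10**]) put her construction into an abstract form and showed that repeatedly adjoining local functions can go on producing new ones. Related work appears in [**1**], [**2**] and [**12**].

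On manifolds, the earlier results point in two directions. Wilken [**14**] proved that a uniform algebra whose maximal ideal space is an interval or a circle is *2-local*: it contains every function which is pieced together from two of its elements (see also [**13**]). On the other hand, Izzo [**6**] constructed a non-local uniform algebra, with smooth generators, on every compact smooth manifold of dimension at least three. This leaves open the case of dimension two.

Our main result (Theorem 2.2) settles that case. Every compact Hausdorff space which contains a 2-cell is the maximal ideal space of a uniform algebra which is not even 2-local. By Wilken's theorem, two is the least dimension of a manifold on which this can happen.

The obstruction to locality that we use is Kallin's. Discs are attached along the boundary of an annulus, and the derivative in the direction of the discs is forced to continue analytically across the annulus. The discs make the space three-dimensional. To obtain a surface we replace them by arcs, and so we need a uniform algebra on an arc with a non-zero bounded point derivation at an end point. We construct one in Theorem 2.1. Such an algebra differs from $C([0,1])$, so it also gives a negative answer to a question of Gelfand [**4**].

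We prove two further results. Theorem 1.3 gives a non-local algebra with two generators, the smallest possible number. Theorem 2.4 shows that 2-locality does not imply locality, and that the intermediate conditions are all distinct. We have not found these two statements in the literature, although we have not been able to check all of the older papers in full.

## 1. Terminology, First Examples and Results

Compact spaces are assumed to be Hausdorff. We write $\mathbb D$ for the open unit disc, $\mathbb T$ for its boundary, and $\|f\|_K$ for the supremum of $|f|$ on $K$. A *uniform algebra* on a compact space $X$ is a closed subalgebra of $C(X)$ which contains the constants and separates points. It is *natural* if every character is evaluation at a point of $X$.

For compact $X\subseteq\mathbb C^n$, the uniform closure of the polynomials on $X$ is denoted $P(X)$. It is natural exactly when $X$ is polynomially convex. A *point derivation* at $x$ is a linear functional $d$ with $d(fg)=f(x)d(g)+g(x)d(f)$.

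**DEFINITION 1.1.** Let $A$ be a natural uniform algebra on $X$ and let $k\ge1$. A function $f\in C(X)$ *belongs $k$-locally to* $A$ if there are open sets $U_1,\dots,U_k$ covering $X$, and $f_1,\dots,f_k\in A$, such that $f=f_i$ on $U_i$ for each $i$. The algebra is *$k$-local* if it contains all such functions.

By compactness, $A$ is local if and only if it is $k$-local for every $k$. For $k=2$ this is the notion used in [**14**] and [**3**].

A uniform algebra on $X$ is *normal* if, given disjoint closed sets $K,L\subseteq X$, it contains a function equal to $0$ on $K$ and $1$ on $L$. A normal uniform algebra is natural ([**11**], Theorem 27.3). It contains partitions of unity subordinate to any finite open cover, so it is also local.

The following standard device transfers examples to larger spaces.

**PROPOSITION 1.2.** Let $A$ be a natural uniform algebra on a closed subset $X$ of a compact space $Z$, and let $A^Z=\{f\in C(Z): f|_X\in A\}$. Then $A^Z$ is a natural uniform algebra on $Z$. It is $k$-local if and only if $A$ is.

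*Proof.* By Tietze's theorem $A^Z$ is a uniform algebra. It contains the ideal $C_0(Z\setminus X)$, and the quotient is $A$. A character which annihilates this ideal is therefore evaluation at a point of $X$. Any other character is evaluation at a point of $Z\setminus X$.

If $A$ is $k$-local, restriction to $X$ shows that $A^Z$ is $k$-local.

Conversely, suppose that $A^Z$ is $k$-local. Let $f\in C(X)$ agree with $f_i\in A$ on $U_i$, where $U_1,\dots,U_k$ is an open cover of $X$. Extend $f$ to $\tilde f\in C(Z)$. Shrink the cover $\{U_i\cup(Z\setminus X)\}$ of $Z$ to an open cover $\{V_i\}$ with $\overline{V_i}\cap X\subseteq U_i$. The function equal to $f_i$ on $X$ and to $\tilde f$ on $\overline{V_i}$ is well defined and continuous, and it extends to an element of $A^Z$. Thus $\tilde f$ belongs $k$-locally to $A^Z$, and so $f\in A$. $\square$

By Mergelyan's theorem, every uniform algebra with one generator is local. We now show that two generators suffice for non-locality. The example is a disc with a sequence of transverse discs attached, a familiar kind of space in this subject. The point is to choose the radii so that one coordinate serves for all the transverse discs. The products below are those used by Horowitz [**5**] in his study of Bergman spaces.

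**THEOREM 1.3.** There is a compact polynomially convex set $X\subseteq\mathbb C^2$ such that $P(X)$ is not 2-local.

*Proof.* Put $Z_0=\{0\}$ and, for $m\ge1$, put $Z_m=\{\zeta\in\mathbb C: 9\zeta^{2^m}=1\}$. These sets lie on distinct circles centred at $0$, and $Z_1=\{\pm\frac13\}$. Let $Z=\bigcup_{m\ge0}Z_m$ and $r_m=(2/3)^m$, and define
$$X=\bigl(\overline{\mathbb D}\times\{0\}\bigr)\cup\bigcup_{m\ge0}\bigl(Z_m\times r_m\overline{\mathbb D}\bigr).$$
Since $r_m\to0$, this set is compact. Let
$$p_n(z)=\prod_{m=1}^n\bigl(1-9z^{2^m}\bigr).$$
Then $8^n\le|p_n|\le10^n$ on $\mathbb T$. The zeros of $zp_n(z)$ are simple and form the set $Z_0\cup\dots\cup Z_n$.

We first show that $X$ is polynomially convex. Let $(z_0,w_0)$ lie in its polynomial hull, so that $|z_0|\le1$. Put $q_n(z)=zp_n(z)$ if $z_0\notin Z$, and $q_n(z)=zp_n(z)/(z-z_0)$ if $z_0\in Z$. In the second case take $n$ large enough for $q_n$ to be a polynomial.

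There is a constant $C$ with $|q_n|\le C\,10^n$ on $\overline{\mathbb D}$. Also $\liminf|q_n(z_0)|>0$. This is clear if $|z_0|=1$, and otherwise it follows from the convergence of $\sum|z_0|^{2^m}$. On the discs with index $m>n$ we have
$$|q_n(z)w^6|\le C\,10^n(2/3)^{6n}=C(640/729)^n\longrightarrow0 .$$
The polynomial $q_n(z)w^6$ vanishes on the rest of $X$, except on the disc over $z_0$ when there is one. Apply the inequality $|q_n(z_0)w_0^6|\le\|q_nw^6\|_X$ and let $n\to\infty$. We obtain $w_0=0$ if $z_0\notin Z$, and $|w_0|\le r_m$ if $z_0\in Z_m$. Hence $(z_0,w_0)\in X$.

Next we claim that every polynomial $h$ in one variable satisfies
$$|h(0)|\le 7\sup_{m\ge1}r_m\|h\|_{Z_m}.\tag{1}$$
Integrating $h(z)/(zp_n(z))$ around $\mathbb T$ gives
$$\Bigl|h(0)+\sum_{m=1}^n\sum_{\zeta\in Z_m}\frac{h(\zeta)}{\zeta p_n'(\zeta)}\Bigr|\le8^{-n}\|h\|_{\mathbb T}.$$
For $\zeta\in Z_m$ with $1\le m\le n$ we have
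$$\zeta p_n'(\zeta)=-2^m\prod_{1\le i\le n,\ i\ne m}\bigl(1-9\zeta^{2^i}\bigr),\qquad \bigl|9\zeta^{2^i}\bigr|=9^{\,1-2^{i-m}}.$$
The last quantity is at least $3$ when $i<m$, and at most $9^{-(i-m)}$ when $i>m$. So each factor with $i<m$ has modulus at least $2$. The factors with $i>m$ have a product of modulus at least $1-\sum_{j\ge1}9^{-j}=\frac78$. Thus $|\zeta p_n'(\zeta)|\ge\frac78\,2^m2^{m-1}$. Since $Z_m$ has $2^m$ points, letting $n\to\infty$ gives
$$|h(0)|\le\frac{16}7\sum_{m\ge1}2^{-m}\|h\|_{Z_m}.$$
As $\sum_{m\ge1}2^{-m}/r_m=3$, this proves (1).

Let $X'$ be the union of the discs with index $m\ge1$. Given a polynomial $Q(z,w)$, apply (1) to $h(z)=\partial_wQ(z,0)$ and use Cauchy's estimate on each disc. We obtain
$$|\partial_wQ(0,0)|\le7\|Q\|_{X'}.\tag{2}$$
Let $f$ equal $w$ on the disc over $0$, and $0$ on the rest of $X$. Then $f=w$ on $X\cap\{|z|<\frac13\}$ and $f=0$ on $X\cap\{z\ne0\}$. So $f$ belongs 2-locally to $P(X)$. If polynomials $Q_j$ converged uniformly to $f$, we should have $\partial_wQ_j(0,0)\to1$ and $\|Q_j\|_{X'}\to0$, contradicting (2). $\square$

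Our other examples come from a general construction, which is a version of the method of Kallin and Sidney. It starts from the following data:

(a) a natural uniform algebra $A_0$ on a compact space $B$;

(b) a compact space $S$, a continuous map $\sigma:S\to B$, and a closed linear subspace $M\subseteq C(S)$ such that $(g\circ\sigma)h\in M$ whenever $g\in A_0$ and $h\in M$;

(c) a natural uniform algebra $E$ on a compact space $Y$, with a non-zero bounded point derivation $d$ at a point $y_0$.

Form a compact space $X$ from the disjoint union of $B$ and $S\times Y$ by identifying $(s,y_0)$ with $\sigma(s)$ for each $s\in S$. Let $\rho:X\to B$ be the retraction which sends $(s,y)$ to $\sigma(s)$.

For $F\in C(X)$ write $F_s(y)=F(s,y)$. The map $s\mapsto F_s$ is norm continuous. So if every $F_s$ lies in $E$, the formula $DF(s)=d(F_s)$ defines an element $DF$ of $C(S)$. Put
$$A=\{F\in C(X): F|_B\in A_0,\ F_s\in E\text{ for all }s\in S,\ DF\in M\}.$$

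**PROPOSITION 1.4.** With this notation:

(i) $A$ is a natural uniform algebra on $X$.

(ii) Suppose that there are $h\in C(S)\setminus M$, an open cover $W_1,\dots,W_k$ of $B$, and $h_1,\dots,h_k\in M$ such that $h=h_i$ on $\sigma^{-1}(W_i)$ for each $i$. Then $A$ is not $k$-local.

*Proof.* (i) The space $A$ is closed because $d$ is bounded. It is an algebra because $D(FG)=(F\circ\sigma)DG+(G\circ\sigma)DF$. It contains $g\circ\rho$ for every $g\in A_0$, so it contains the constants and separates the points of $B$.

For $h\in C(S)$ and $f\in E$ with $f(y_0)=0$, let $h\otimes f$ be the function equal to $h(s)f(y)$ on $S\times Y$ and to $0$ on $B$. Since $d(f^2)=0$, every $h\otimes f^2$ lies in $A$. These functions separate each point of $X\setminus B$ from every other point of $X$.

Let $\varphi$ be a character of $A$. Suppose first that $\varphi$ annihilates every function which vanishes on $B$. Then $\varphi(H)=\varphi((H|_B)\circ\rho)$ for all $H\in A$, so $\varphi$ is evaluation at a point of $B$.

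Otherwise, choose $F\in A$ vanishing on $B$ with $\varphi(F)=1$. Let $T$ be the algebra of all $G\in C(S\times Y)$ whose slices $G_s$ lie in $E$. A partition of unity argument shows that $C(S)\otimes E$ is dense in $T$. Hence every character of $T$ is evaluation at a point of $S\times Y$.

For $G\in T$, the function $GF^2$, extended by zero on $B$, satisfies $D(GF^2)=0$ and so lies in $A$. Put $\psi(G)=\varphi(GF^2)$. Then $\psi(1)=1$ and
$$\psi(G)\psi(G')=\varphi(GG'F^4)=\psi(GG').$$
Thus $\psi$ is evaluation at some point $(s,y)$. For $H\in A$ we get $\varphi(H)=\varphi(HF^2)=H(s,y)$.

(ii) Choose $e\in E$ with $e(y_0)=0$ and $d(e)=1$. Then $D(h\otimes e)=h$, so $h\otimes e\notin A$. However, $h\otimes e$ agrees with $h_i\otimes e\in A$ on the open set $\rho^{-1}(W_i)$, and these sets cover $X$. $\square$

**EXAMPLE 1.5.** Let $B=\{z:1\le|z|\le2\}$, and let $A_0$ consist of the continuous functions on $B$ which are holomorphic in its interior. Take $S=\partial B$, let $\sigma$ be the inclusion, and put $M=A_0|_S$. This subspace is closed by the maximum principle.

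Let $h$ equal $1$ on the outer circle and $0$ on the inner one. Then $h\notin M$, since an element of $A_0$ has the same mean value on the two circles. But $h$ agrees with the constant $1$ over $W_1=B\cap\{|z|>1\}$, and with the constant $0$ over $W_2=B\cap\{|z|<2\}$. So, for every choice of the data (c), the algebra $A$ is natural and is not 2-local. $\square$

If $E$ is the disc algebra and $d(f)=f'(0)$, this is an example of Kallin's type on an annulus with two solid tori attached. For $X$ to be a surface, we want $Y$ to be an arc with $y_0$ at one end.

## 2. Algebras on Manifolds

The algebra on the arc will consist of limits of functions which are piecewise polynomials in a space-filling curve. At the junctions we require the polynomials to agree to very high order. This constraint is strong enough to keep a derivative bounded, yet weak enough to allow locally constant pieces.

**THEOREM 2.1.** There is a normal uniform algebra $E$ on $[0,1]$ which has a non-zero bounded point derivation at $0$.

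*Proof.* A *triadic interval of generation $n$* is an interval $[j3^{-n},(j+1)3^{-n}]\subseteq[0,1]$ with $j$ an integer. We denote the three closed thirds of such an interval $I$, from left to right, by $I_1,I_2,I_3$.

*Step 1: the rectangles.* To each triadic interval $I$ we assign an open rectangle $R_I\subseteq\mathbb C$ and two distinct points $a_I,b_I\in R_I$. For $I=[0,1]$ we take the square $\{x+iy:|x|<1,\ |y|<1\}$ and the points $0$ and $\frac12$.

Suppose that the choices have been made for $I$. Divide $R_I$ into three equal strips, vertically if the generation of $I$ is even and horizontally if it is odd. Let $R'$ and $R''$ be the two open rectangles formed by the middle strip together with one of the outer strips. Then $R_I=R'\cup R''$, and $R'\cap R''$ is a non-empty open rectangle.

Let $R_{I_1}$ be one of $R',R''$ which contains $a_I$, and let $R_{I_2}$ be the other. Let $R_{I_3}$ be one of $R',R''$ which contains $b_I$. Choose distinct points $p_I,q_I\in(R'\cap R'')\setminus\{a_I,b_I\}$ and put
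$$(a_{I_1},b_{I_1})=(a_I,p_I),\qquad(a_{I_2},b_{I_2})=(p_I,q_I),\qquad(a_{I_3},b_{I_3})=(q_I,b_I).$$
The diameter of $R_I$ tends to zero, uniformly, as the generation increases.

*Step 2: the curve.* Given $t\in[0,1]$, choose a nested sequence of triadic intervals containing $t$, one from each generation. Let $\gamma(t)$ be the unique point common to the closures of the corresponding rectangles.

There are two such sequences only when $t$ is the common end point of $I_1$ and $I_2$, or of $I_2$ and $I_3$, for some $I$. Both sequences then give $p_I$, or both give $q_I$. So $\gamma$ is well defined, and it sends the left and right end points of each $I$ to $a_I$ and $b_I$ respectively.

We have $\gamma(I)\subseteq\overline{R_I}$, and this implies that $\gamma$ is continuous. Since $\overline{R_I}=\overline{R_{I_1}}\cup\overline{R_{I_2}}$, each point of $\overline{R_I}$ lies in a nested sequence of the closed rectangles. Hence
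$$\gamma(I)=\overline{R_I}.\tag{3}$$

*Step 3: the orders of contact.* List all the triadic intervals in order of non-decreasing generation. Let $\mathcal P_0=\{[0,1]\}$. Obtain the partition $\mathcal P_m$ from $\mathcal P_{m-1}$ by replacing the $m$th interval of the list by its three thirds. Two new division points appear at stage $m$, and we shall assign to both of them an integer $N_m\ge1$, called their *order*.

Once $N_1,\dots,N_m$ are fixed, let $H_m$ be the space of families $f=(f_I)_{I\in\mathcal P_m}$, with $f_I$ bounded and holomorphic on $R_I$, which satisfy the following condition.

$(*)$ If $I,J\in\mathcal P_m$ are adjacent and their common end point $t$ has order $N$, then $f_I-f_J$ vanishes to order at least $N$ at the point $\gamma(t)\in R_I\cap R_J$.

Put $\|f\|=\max_I\|f_I\|_{R_I}$. Put $\delta(f)=f_I'(0)$, where $I$ is the leftmost interval of $\mathcal P_m$; note that $0=a_I\in R_I$. Let $c_m$ be the norm of $\delta$ on $H_m$. We claim that the orders can be chosen so that $c_m<2$ for every $m$.

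By Cauchy's estimate, $c_0\le1$. Suppose that $c_{m-1}<2$, and let $I$ be the interval which is divided at stage $m$. Fix $c$ with $c_{m-1}<c<2$. If no choice of $N_m$ gives $c_m<2$, then for each $N$ there is a family $f^{(N)}$, satisfying $(*)$ with $N_m=N$, such that
$$\|f^{(N)}\|\le1,\qquad|\delta(f^{(N)})|\ge c.$$
By Montel's theorem, a subsequence converges locally uniformly on each of the finitely many rectangles to a family $g$. We have $\|g\|\le1$ and $|\delta(g)|\ge c$, and $g$ satisfies $(*)$ at all the old division points. Moreover, $g_{I_1}-g_{I_2}$ vanishes to infinite order at $p_I$, and $g_{I_2}-g_{I_3}$ vanishes to infinite order at $q_I$.

Since $R_{I_1}\cap R_{I_2}$ is connected, $g_{I_1}$ and $g_{I_2}$ agree there. Together they define a holomorphic function $G$ on $R_{I_1}\cup R_{I_2}=R_I$, with $|G|\le1$. The function $g_{I_3}$ agrees with $G$ near $q_I$, and hence on all of $R_{I_3}$. In particular $G=g_{I_1}$ near $a_I$ and $G=g_{I_3}$ near $b_I$.

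Replacing the three entries $g_{I_1},g_{I_2},g_{I_3}$ by $G$ therefore gives an element of the unit ball of $H_{m-1}$, at which $\delta$ takes the value $\delta(g)$. This contradicts $c>c_{m-1}$, and the claim follows by induction.

*Step 4: the algebra.* Let $f\in H_m$ be a family of polynomials. Associate with it the function on $[0,1]$ which equals $f_I\circ\gamma$ on each $I\in\mathcal P_m$. By $(*)$ this function is well defined and continuous. By (3) its supremum norm is $\|f\|$.

These functions form a unital algebra $E_m$, and we regard $\delta$ as a functional on $E_m$. It is a point derivation at $0$, of norm less than $2$. Using the same polynomial on all three thirds of the divided interval shows that $E_{m-1}\subseteq E_m$, and that the definitions of $\delta$ are consistent.

Let $E$ be the uniform closure of $\bigcup_mE_m$. Then $\delta$ extends to a bounded point derivation $d$ on $E$ at $0$. It is non-zero, since $\gamma\in E_0$ and $d(\gamma)=1$.

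*Step 5: normality.* Every triadic interval $I$ belongs to some $\mathcal P_m$. Let $N$ be a positive integer at least as large as $N_1,\dots,N_m$. Since $a_I\ne b_I$, Hermite interpolation gives a polynomial $P$ such that $P$ vanishes to order at least $N$ at $a_I$, and $P-1$ vanishes to order at least $N$ at $b_I$. Use $P$ on $I$, the constant $0$ on the intervals to its left, and the constant $1$ on those to its right. We obtain a function $\chi_I\in E$ which is $0$ to the left of $I$ and $1$ to the right of $I$.

Let $K,L\subseteq[0,1]$ be disjoint closed sets. Only finitely many components of $[0,1]\setminus(K\cup L)$ have one end point in $K$ and the other in $L$. Choose a triadic interval inside each of them. No component of the complement of the chosen intervals meets both $K$ and $L$. A linear combination of $1$ and the corresponding functions $\chi_I$ can take any prescribed constant values on these components. In particular, one such combination is $0$ on $K$ and $1$ on $L$. Thus $E$ separates points and is normal. $\square$

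We can now prove the main result.

**THEOREM 2.2.** Let $Z$ be a compact space which contains a homeomorphic copy of the closed disc. Then there is a natural uniform algebra on $Z$ which is not 2-local. In particular, every compact surface is the maximal ideal space of a non-local uniform algebra.

*Proof.* The algebra $E$ of Theorem 2.1 is normal and hence natural. We may therefore use it in Example 1.5, with $Y=[0,1]$ and $y_0=0$. The resulting algebra is natural on $X$ and is not 2-local.

Here $X$ is the annulus $B$ with a collar $\mathbb T\times[0,1]$ attached, along $\mathbb T\times\{0\}$, to each boundary circle. So $X$ is itself homeomorphic to a closed annulus, and it embeds in $Z$. Now apply Proposition 1.2. $\square$

Wilken's theorem ([**14**]; see also [**3**], Section 4) states that natural uniform algebras on $[0,1]$ and on $\mathbb T$ are 2-local. We obtain the following characterisation.

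**COROLLARY 2.3.** A compact connected topological manifold, with or without boundary, carries a natural uniform algebra which is not 2-local if and only if its dimension is at least two.

All our non-local examples so far fail already for covers by two sets. If finitely many points of a surface may be identified, then the number of sets needed can be prescribed.

**THEOREM 2.4.** Let $k\ge1$. There are a compact set $X\subseteq\mathbb R^3$, which is a union of $k+1$ closed 2-cells meeting in finitely many points, and a natural uniform algebra on $X$ which is $k$-local but not $(k+1)$-local. Consequently, such an algebra exists on every compact manifold of dimension at least three.

*Proof.* Let $\Lambda=\{0,\dots,k\}$, and choose distinct points $\zeta_0,\dots,\zeta_k\in\mathbb T$. Form $B$ from $\Lambda\times\overline{\mathbb D}$ by making the following identifications. All the centres $(j,0)$ are identified to one point. For each $l\in\Lambda$, the points $(j,\zeta_l)$ with $j\ne l$ are identified to one point $v_l$.

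Let $A_0$ be the algebra of continuous functions on $B$ which are holomorphic on each of the $k+1$ open discs. Polynomial interpolation shows that $A_0$ separates the points of $B$.

To see that $A_0$ is natural, regard it as a subalgebra of the direct sum of $k+1$ disc algebras. It contains the ideal of functions which vanish at $0,\zeta_0,\dots,\zeta_k$ in every disc. A character which does not annihilate this ideal extends to the direct sum. A character which does annihilate it factors through the algebra of all functions on a finite subset of $B$. In both cases it is a point evaluation.

Let $S=\Lambda\times\mathbb T$, write $T_j=\{j\}\times\mathbb T$, and let $\sigma:S\to B$ be the quotient map. Let $M$ consist of those $h\in C(S)$ such that each $h|_{T_j}$ extends to a function $h^j$ in the disc algebra, and
$$\sum_{j=0}^kh^j(0)=0.$$
This subspace is closed. It satisfies (b), because a function in $A_0$ takes the same value at all the centres. Take $E$ and $d$ from Theorem 2.1, and let $A$ be the natural uniform algebra on $X$ given by Proposition 1.4.

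A disc with a collar attached is again a disc. So $X$ is obtained from $k+1$ disjoint closed discs by identifying finitely many interior points in groups. It embeds in $\mathbb R^3$: place the discs disjointly and, for each group, draw out thin fingers along polygonal arcs which meet only at a common tip.

We show first that $A$ is not $(k+1)$-local. No point of $B$ lies in all the sets $\sigma(T_l)$, since $v_l\notin\sigma(T_l)$. Hence the $k+1$ open sets $W_l=B\setminus\sigma(T_l)$ cover $B$. Let $1_l$ be the characteristic function of $T_l$. Then $1_0\notin M$, whereas $1_0-1_l\in M$, and these two functions agree on $\sigma^{-1}(W_l)$. Proposition 1.4(ii) now applies.

It remains to show that $A$ is $k$-local. Let $F\in C(X)$ agree with $F_i\in A$ on $U_i$, where $U_1,\dots,U_k$ is an open cover of $X$. Then $F$ is holomorphic on each open disc of $B$, so $F|_B\in A_0$. Each slice $F_s$ belongs locally to $E$, and so lies in $E$ because $E$ is normal. Thus $h=DF$ is defined, and we must prove that $h\in M$.

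If $f\in E$ vanishes near $0$, normality gives $u\in E$ with $u(0)=1$ and $uf=0$. Therefore $d(f)=d(uf)=0$. It follows that $h$ agrees with $h_i=DF_i\in M$ on $V_i=\sigma^{-1}(U_i\cap B)$. The sets $V_i$ form an open cover of $S$.

Suppose that $V_i\cap V_{i'}$ meets $T_j$. Then $h_i$ and $h_{i'}$ agree on an arc of $T_j$. A function in the disc algebra which vanishes on an arc of $\mathbb T$ is zero, so $h_i=h_{i'}$ on all of $T_j$. As $T_j$ is connected, we conclude that $h=h_i$ on all of $T_j$ whenever $V_i$ meets $T_j$.

Finally, some $V_i$ meets every $T_j$. If not, choose for each $i$ an index $j(i)$ with $V_i\cap T_{j(i)}=\emptyset$. Since $\Lambda$ has $k+1$ elements, there is an $l\in\Lambda$ different from $j(1),\dots,j(k)$. The point $v_l$ lies in some $U_i$. Then $(j(i),\zeta_l)\in V_i\cap T_{j(i)}$, a contradiction.

Hence $h=h_i\in M$ for some $i$, and $F\in A$. The assertion about manifolds follows from Proposition 1.2. $\square$

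## 3. Open Questions

**1.** The algebras in [**6**] have smooth generators, whereas the algebra of Theorem 2.2 is built from a space-filling curve. Is there a non-local natural uniform algebra on a compact smooth surface which is generated by $C^1$ functions?

**2.** Can Theorems 1.3 and 2.2 be combined? That is, is there a polynomially convex set $X\subseteq\mathbb C^2$, homeomorphic to a compact surface with boundary, such that $P(X)$ is not local?

**3.** For $k\ge2$, the proof of Theorem 2.4 uses several discs which meet at an interior point. Is every 2-local natural uniform algebra on a compact surface local? Is every doubly generated 2-local uniform algebra local?

**4.** Theorem 2.2 applies to every compact plane set with non-empty interior. We do not know whether a compact plane set with empty interior can be the maximal ideal space of a non-local uniform algebra.

## References

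[**1**] Batikyan, B. T. and Gorin, E. A. (1976): 'A Remark on Non-Local Algebras', *Zap. Nauchn. Sem. LOMI*, 65, 172–177. English translation: *J. Soviet Math.*, 16 (1981), 1167–1170.

[**2**] Blumenthal, R. G. (1970): 'The Spectrum of a Function Algebra', *Proc. Am. Math. Soc.*, 25, 343–346.

[**3**] Feinstein, J. F. and Somerset, D. W. B. (2000): 'Non-Regularity for Banach Function Algebras', *Studia Math.*, 141, 53–68.

[**4**] Gelfand, I. M. (1957): 'On the Subrings of a Ring of Continuous Functions', *Usp. Mat. Nauk*, 12, no. 1, 249–251.

[**5**] Horowitz, C. (1974): 'Zeros of Functions in the Bergman Spaces', *Duke Math. J.*, 41, 693–710.

[**6**] Izzo, A. J. (2012): 'Nonlocal Uniform Algebras on Three-Manifolds', *Pacific J. Math.*, 259, no. 1, 109–116.

[**7**] Kallin, E. (1963): 'A Nonlocal Function Algebra', *Proc. Nat. Acad. Sci. U.S.A.*, 49, 821–824.

[**8**] Sidney, S. J. (1968): 'Properties of the Sequence of Closed Powers of a Maximal Ideal in a Sup-Norm Algebra', *Trans. Am. Math. Soc.*, 131, 128–148.

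[**9**] Sidney, S. J. (1971): 'High-Order Non-Local Uniform Algebras', *Proc. Lond. Math. Soc.* (3), 23, 735–752.

[**10**] Sidney, S. J. (1974): 'More on High-Order Non-Local Uniform Algebras', *Illinois J. Math.*, 18, 177–192.

[**11**] Stout, E. L. (1971): 'The Theory of Uniform Algebras', Tarrytown-on-Hudson, New York: Bogden and Quigley.

[**12**] Varshavskii, A. D. (1969): 'A Function Algebra of the Second Degree on Non-Localness', *Math. USSR Sb.*, 9, no. 2, 253–266.

[**13**] Wells, D. M. (1973): 'Function Algebras on the Interval and Circle', *Studia Math.*, 45, 291–293.

[**14**] Wilken, D. R. (1966): 'Approximate Normality and Function Algebras on the Interval and the Circle', in *Function Algebras* (Proc. Internat. Sympos., Tulane Univ., 1965), Chicago: Scott, Foresman, 98–111.
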